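\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.9cm,a4paper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{\underline{#1}}\ }

\begin{document}
\title[Martin boundary and local limit theorem in finite volume]{Martin boundary and local limit theorem for Brownian motion on negatively curved manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the universal cover of a complete manifold of finite volume and pinched negative curvature. We prove the Ancona inequality on the thick part up to the bottom of the spectrum $\lambda_0$, and deduce that the $\lambda_0$-Martin boundary is the Gromov boundary. When the cusps are hyperbolic, we determine the asymptotics of the heat kernel, apart from two borderline cases. The factor $t^{-3/2}$ of the compact case can be replaced by $t^{-\alpha}$ for any large real $\alpha$. It is replaced by $t^{-5/6}e^{-ct^{1/3}}$ whenever the curvature is at most $-1$ and not constant.
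\end{abstract}
\maketitle

\section{Introduction}
The long time behavior of Brownian motion is encoded in the heat kernel $p(t,x,y)$ and in the positive eigenfunctions of the Laplacian, which are described by Martin boundaries. In pinched negative curvature, Ancona \cite{A} identified the $\lambda$-Martin boundary with the Gromov boundary for $\lambda$ strictly below the bottom of the spectrum $\lambda_0$. The heat kernel, however, is governed by $\lambda_0$ itself. Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{G} reached this value for random walks on hyperbolic groups. Ledrappier and Lim \cite{LL} did so on universal covers of closed negatively curved manifolds, and proved the local limit theorem
\begin{equation}\label{LLT}
p(t,x,y)\sim c(x,y)\,t^{-3/2}e^{-\lambda_0t},\qquad c(x,y)>0 .
\end{equation}
With a view to \eqref{LLT}, Hong and Lim \cite{HL} identified the $\lambda_0$-Martin boundary of hyperbolic metric graphs; see \cite{Ho} for trees. In all these works the quotient is compact. Here we only assume that it has finite volume.

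Let $M=\G\backslash X$ be a complete non-compact manifold of finite volume and dimension $n=m+1\ge2$, with universal cover $X$ and sectional curvature in $[-b^2,-a^2]$, $a>0$. Let $p(t,x,y)$ be the kernel of $e^{t\Delta}$ on $X$, let $\lambda_0>0$ be the bottom of the spectrum of $-\Delta$ on $X$, and put
$$G_\lambda(x,y)=\int_0^\infty e^{\lambda t}p(t,x,y)\,dt .$$
Our first result is the Ancona--Gou\"ezel inequality on the thick part.

\begin{thm}\label{T1}
For every compact set $E\subset M$ there is $C$ with the following property. If $\lambda\in[0,\lambda_0]$, if $y\in[x,z]$ projects into $E$, and if $d(x,y),d(y,z)\ge1$, then
$$C^{-1}G_\lambda(x,y)G_\lambda(y,z)\le G_\lambda(x,z)\le CG_\lambda(x,y)G_\lambda(y,z).$$
\end{thm}

Fix $o\in X$. The \emph{$\lambda$-Martin boundary} consists of the limits of the kernels $K_\lambda(\cdot,z)=G_\lambda(\cdot,z)/G_\lambda(o,z)$ as $z\to\infty$.

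\begin{thm}\label{T2}
For every $\lambda\in[0,\lambda_0]$, the $\lambda$-Martin compactification of $X$ is the Gromov compactification $\overline X=X\cup\partial X$.
\end{thm}

The heat kernel depends on two series. We call $M$ \emph{divergent} if $\sum_{\gamma\ne1}G_{\lambda_0}(o,\gamma o)^2=\infty$, and \emph{convergent} otherwise. A cusp with group $P$ is \emph{resonant} if $\sum_{g\in P\setminus\{1\}}G_{\lambda_0}(o,go)=\infty$, and $M$ is resonant if one of its cusps is. For instance, hyperbolic manifolds are divergent and resonant.

\begin{thm}\label{T3}
If $M$ is not resonant, then \eqref{LLT} holds if and only if $M$ is divergent.
\end{thm}

We say that $M$ has \emph{hyperbolic cusps} if the curvature is $-1$ outside a compact set and the cusp sections are tori. Then $\lambda_0\le m^2/4$, and we set
$$s=\sqrt{m^2/4-\lambda_0},\qquad \alpha=\frac{m}{\min(2s,2)}\in(0,\infty].$$
The next theorem is our main result.

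\begin{thm}\label{T4}
Let $M$ have hyperbolic cusps. Exclude the case where $M$ is resonant and $s=1$, and the case where $M$ is resonant, convergent and $s=0$. Then
$$p(t,x,y)\sim c(x,y)\,\rho(t)\,e^{-\lambda_0t}\qquad(t\to\infty)$$
for a positive function $c$, where $\rho$ is as follows.
\begin{enumerate}
\item If $M$ is divergent, and is not resonant or has $\alpha>3$, then $\rho(t)=t^{-3/2}$.
\item If $M$ is divergent and resonant with $\alpha\le3$, then $\alpha>2$. Moreover $\rho(t)=t^{-\alpha/(\alpha-1)}$ for $\alpha<3$, and $\rho(t)=t^{-3/2}(\log t)^{-1/2}$ for $\alpha=3$.
\item If $M$ is convergent and resonant, then $\alpha>2$ and $\rho(t)=t^{-\alpha}$.
\item If $M$ is convergent and not resonant, then $\lambda_0=m^2/4$ and
$$\rho(t)=t^{-5/6}\exp\big(-3(\pi m/2)^{2/3}\,t^{1/3}\big).$$
\end{enumerate}
\end{thm}

The last law has a simple interpretation. Staying within depth $\ell$ in one horoball costs $e^{-\pi^2t/\ell^2}$, and finding the starting point again costs $e^{-m\ell}$. This law holds under a natural curvature condition.

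\begin{thm}\label{T5}
\begin{enumerate}
\item If $M$ has hyperbolic cusps and its curvature is at most $-1$ and not constant, then $M$ is in case \emph{(4)}.
\item If $M$ has hyperbolic cusps, $n\le3$ and $\lambda_0\le3m^2/16$, then $M$ is in case \emph{(1)}.
\item Every finite volume hyperbolic manifold with toral cusps carries negatively curved metrics with hyperbolic cusps in case \emph{(4)}, and in case \emph{(3)} with any sufficiently large real $\alpha$.
\end{enumerate}
\end{thm}

Thus, among manifolds with hyperbolic cusps and curvature at most $-1$, the law \eqref{LLT} characterizes constant curvature. We leave open the two excluded cases, and we give no example of case (2).

The closest earlier results concern finitely supported random walks on relatively hyperbolic groups. Ancona inequalities for them are proved in \cite{GGPY, DG}, and resonance is the analog of the spectral degeneracy of \cite{DG}. The exponent $3/2$ is obtained in \cite{D}, and other rational exponents in \cite{CG, DPT1, DPT2}. Those theorems do not apply here, because Brownian motion watched on the thick part makes jumps with heavy tails that depend on $\lambda$. These jumps produce the continuum of exponents and the law (4). Our dichotomy also parallels the one for Poincar\'e series in \cite{DOP}. Laws resembling (4) are known on lamplighter groups \cite{R}.

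Section \ref{S2} collects basic estimates. In Section \ref{S3} we prove Theorems \ref{T1} and \ref{T2}, using the barriers of \cite{G}, an induction on concentric balls as in \cite{GGPY}, and an argument of Margulis \cite{M}. In Section \ref{S4} we study the Green function along a hyperbolic cusp. Sections \ref{S5} and \ref{S6} treat the divergent and convergent cases, and Section \ref{S7} proves Theorem \ref{T5}.

\section{Preliminaries: cusps and Green functions}\label{S2}
Constants $c,C>0$ may change from line to line and do not depend on $\lambda\in[0,\lambda_0]$. We write $f\asymp g$ for $cg\le f\le Cg$.

\subsection{Geometry of cusps}
By \cite{B}, there is a $\G$-invariant family of closed horoballs at mutual distance at least $2$, with finitely many orbits, such that $\G$ acts cocompactly on the closure $X_0$ of their complement. Let $H_i$ be representatives of the orbits. The stabilizer $P_i$ of $H_i$ is finitely generated and virtually nilpotent, and acts cocompactly on $\partial H_i$. We may assume that $o$ is at distance at least $1$ from the horoballs. Put $O=\G o$ and $|x|=d(o,x)$, and let $X_R$ be the $R$-neighborhood of $X_0$.

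For $H=\gamma H_i$, let $\xi_H$ be its point at infinity, $\pi_H$ the nearest point projection to $H$, and $O_H=\gamma P_io$. For $x\notin H$, choose measurably and equivariantly a point $x_H\in O_H$ nearest to $\pi_Hx$. We use the following standard consequences of hyperbolicity, where $D_0$ is a constant.
\begin{enumerate}
\item[(G1)] Every triangle has a \emph{center}, that is, a point within $D_0$ of its three sides.
\item[(G2)] If $x\notin H$, and $z\in H$ or $d(\pi_Hx,\pi_Hz)\ge D_0$, then $[x,z]$ passes within $D_0$ of $\pi_Hx$.
\item[(G3)] Up to a bounded error, a segment with ends $x,z\notin H$ reaches depth $\frac12d(\pi_Hx,\pi_Hz)$ in $H$. For a triangle with vertices outside $H$, the depth of a center is the least of these three numbers, again up to a bounded error.
\item[(G4)] If a segment with ends in $X_0$ passes within $D$ of $y\in O$, then it meets $X_0$ within distance $C(D)$ of $y$.
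\end{enumerate}

\subsection{Green functions}
To avoid the singularity on the diagonal, we use
$$U(x,y)=U_\lambda(x,y)=\int_1^\infty e^{\lambda t}p(t,x,y)\,dt .$$
The parabolic Harnack inequality and the Gaussian bounds of \cite{LY} give
\begin{gather}
U(x,y)\le CU(x',y)\ \text{ if }d(x,x')\le1,\qquad U(x,y)\ge e^{-C(1+d(x,y))},\label{har}\\
U(x,y)\le G_\lambda(x,y)\le(1+Ce^{-d(x,y)})U(x,y)\ \text{ if }d(x,y)\ge1.\label{GU}
\end{gather}
The semigroup property gives, for $\lambda<\lambda_0$,
\begin{equation}\label{der}
0\le\partial_\lambda U(x,y)-\int_XU(x,z)U(z,y)\,dz\le2U(x,y).
\end{equation}

\begin{lem}
The kernel $U_{\lambda_0}$ is finite.
\end{lem}
\begin{proof}
Otherwise the positive $\lambda_0$-harmonic functions are the multiples of a single function $h$ \cite{Su2}. By \eqref{har} and elliptic estimates, $U_\lambda/U_\lambda(o,o)$ has a limit point as $\lambda\to\lambda_0$. It is symmetric, $\G$-invariant and $\lambda_0$-harmonic in each variable, so it equals $c\,h(x)h(y)$, and $h$ is $\G$-invariant. Then $h$ is a positive strictly superharmonic function on $M$. This is impossible, since a complete manifold of finite volume is recurrent.
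\end{proof}

Let $\omega$ be Brownian motion. Expectations involving a stopping time $T$ are taken on $\{T<\infty\}$. If $v$ is $U(\cdot,z)$ or a positive $\lambda$-harmonic function, then $\E_x[e^{\lambda T}v(\omega_T)]\le v(x)$. Let $T$ be the hitting time of $\overline B(y,1)$, where $y\in X_0$. The strong Markov property gives $G_\lambda(x,y)=\E_x[e^{\lambda T}G_\lambda(\omega_T,y)]$. Hence
\begin{equation}\label{easy}
\E_x[e^{\lambda T}]\asymp U(x,y)\quad\text{and}\quad v(x)\ge c\,U(x,y)v(y)\qquad(y\in X_0).
\end{equation}
Put $S(\lambda)=\sum_{x\in O}U(o,x)^2$. It is finite for $\lambda<\lambda_0$, by \eqref{har} and \eqref{der}.

\begin{lem}\label{sph}
We have $\sum_{x\in O,\ j\le|x|<j+1}U(o,x)^2\le C$ for all $j$, and $\sum_{g\in P_i}U(o,go)^2\le C$.
\end{lem}
\begin{proof}
We may assume $\lambda<\lambda_0$. For the first bound we follow \cite[Lemmas 2.4, 2.5]{G}. Powers of two independent hyperbolic elements give a finite set $F\subset\G$ such that, for any $\gamma,\gamma'$, some $f\in F$ satisfies $|\gamma f\gamma'o|\ge|\gamma o|+|\gamma'o|-C$. Then $\gamma o$ is close to $[o,\gamma f\gamma'o]$. So $\gamma f\gamma'$ and $\lfloor|\gamma o|\rfloor$ determine $(\gamma,\gamma')$ up to boundedly many choices. By \eqref{easy}, the sums $a_j$ of the statement satisfy $a_ja_l\le C\sum_{|i-j-l|\le C}a_i$. Since $\sup a_j$ is finite, it is at most $C$.

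Next fix $\gamma\notin P_i$. By residual finiteness and ping-pong, some subgroup $P'$ of finite index in $P_i$ generates a free product with $\gamma P'\gamma^{-1}$. Let $\sigma=\sum_{g\in P'\setminus\{1\}}U(o,go)^2$. Summing \eqref{easy} over alternating words gives $\sum_l(c\sigma)^l\le CS(\lambda)<\infty$. Thus $\sigma\le1/c$, and \eqref{har} gives the bound for $P_i$.
\end{proof}

For each cusp we define
\begin{align*}
w_i^{-1}&=\sum_{g\in P_i}U(o,go),& J_i&=\sum_{g,g'\in P_i}U(o,go)U(go,g'o)U(g'o,o),\\
I_i&=\int_{H_i}U(o,y)^2dy,& T_i&=\sum_{g\in P_i}U(o,go)\int_{H_i}U(o,y)U(y,go)\,dy .
\end{align*}
By \eqref{har}, $I_i+J_i\le CT_i$, and the matrix $U$ has norm at most $C/(\lambda_0-\lambda)$ on $\ell^2(O)$. Since $P_i$ is amenable, $w_i^{-1}$ is the norm of its restriction to $P_io$. In particular $w_i\ge c(\lambda_0-\lambda)$.

\begin{lem}\label{NT}
If the $i$-th cusp is not resonant, then $T_i(\lambda_0)<\infty$.
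\end{lem}
\begin{proof}
Let $\lambda=\lambda_0$. Brownian motion leaves $H_i$ almost surely, since $M$ is recurrent. Hence $\sum_{g\in P_i}G_0(go,y)\ge c$ for $y\in H_i$. The semigroup property gives $U\ge\lambda_0G_0U$, so $w_i^{-1}\ge c\int_{H_i}U(o,y)\,dy$. By \eqref{har}, the integrable function $U(o,\cdot)$ is bounded on $H_i$. Therefore $I_i<\infty$, and $T_i\le w_i^{-1}I_i$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Martin boundary}\label{S3}
\subsection{Proof of the Ancona--Gou\"ezel inequality}
We construct barriers which avoid the deep parts of the horoballs. Fix $\zeta\in\overline X\setminus\{o\}$. Set $\theta_\zeta(y)=\angle_o(\zeta,y)$ on $X_0\setminus\{o\}$. On a horoball $H$, set
$$\theta_\zeta(y)=(1-\chi(y))\angle_o(\zeta,y)+\chi(y)\angle_o(\zeta,\xi_H),\qquad\chi(y)=\min(1,d(y,X_0)).$$
For $y\in H$ the Gromov product $(y|\xi_H)_o$ is at least $|y|/2$, so $\angle_o(y,\xi_H)\le Ce^{-a|y|/2}$. Hence $\theta_\zeta$ is locally constant outside $X_1$, and
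\begin{equation}\label{theta}
|\theta_\zeta(y)-\angle_o(\zeta,y)|+|\nabla\theta_\zeta(y)|\le Ce^{-a|y|/2}\qquad(|y|\ge1).
\end{equation}

\begin{lem}\label{pre}
For every $A>0$ there are $N$ and $r_0$ with the following property. Let $r\ge r_0$, $r<|x|\le2r$ and $|z|\le2r$. For some $t\in[2/r,(2N+1)/r]$, the hitting time $T$ of $\overline B(o,r)\cup\{\theta_x=t\}$ satisfies
$$\E_x\big[e^{\lambda T}U(\omega_T,z);\ |\omega_T|>r\big]\le e^{-Ar}.$$
\end{lem}
\begin{proof}
\step{Step 1. Decomposition along barriers:}
Choose $D$ so that the balls $B(y,D)$, $y\in O$, cover $X_1$. Choose $t_j$ uniformly and independently in $[2j/r,(2j+1)/r]$, for $1\le j\le N$. Let $O_j$ be the set of $y\in O$ such that $B(y,D)$ meets $\{\theta_x=t_j\}\setminus\overline B(o,r)$. Almost surely these balls cover that level set, because $\theta_x$ takes countably many values outside $X_1$.

Take $t=t_N$. A path contributing to the expectation meets the $N$ level sets in order. Any stopping time $T'$ satisfies $\E_{x'}[e^{\lambda T'};\omega_{T'}\in B(y,D)]\le CU(x',y)$. By the strong Markov property and \eqref{har}, the expectation is at most
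\begin{equation}\label{chain}
C^Ne^{Cr}\sum_{y_j\in O_j}U(o,y_1)U(y_1,y_2)\cdots U(y_N,o).
\end{equation}

\step{Step 2. Choice of the barriers:}
By \eqref{theta}, a point $y$ lies in $O_j$ with probability at most $Cre^{-a|y|/2}$, and only if $|y|\ge r-D$. If $y\in O_j$ and $y'\in O_{j+1}$, then $\angle_o(y,y')\ge1/(2r)$, so $[y,y']$ passes within $C\log r$ of $o$. The number of such pairs in the $\G$-orbit of $(o,y'')$ is at most $r^C(1+|y''|)$. Since $|y|+|y'|\ge\max(|y''|,2r-2D)$, the mean of $\sum_{O_j\times O_{j+1}}U(y,y')^2$ is at most
$$r^Ce^{-ar/4}\sum_{y''\in O}(1+|y''|)e^{-a|y''|/4}U(o,y'')^2 .$$
The series is bounded by Lemma \ref{sph}. The mean of $\sum_{O_j}U(o,y)^2$ obeys the same bound. So for large $r$ we can choose the $t_j$ to make all these sums at most $e^{-ar/5}$. By the Cauchy--Schwarz inequality, \eqref{chain} is then at most $C^Ne^{Cr-Nar/10}$. Take $N$ large.
\end{proof}

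\begin{proof}[Proof of Theorem \ref{T1}]
We prove that for every $D$,
\begin{equation}\label{anc}
U(x,z)\asymp U(x,y)U(y,z)\qquad\text{if }y\in X_0,\ d(y,[x,z])\le D.
\end{equation}
The theorem follows by \eqref{har} and \eqref{GU}. The lower bound is \eqref{easy}. For the upper bound we may take $y=o$, and by \eqref{har} we may assume that $|x|$ and $|z|$ are large. Then $\angle_o(x,z)\ge\vartheta$ for some $\vartheta=\vartheta(D)>0$. We must bound
$$\Theta_\lambda(x,z)=\frac{U(x,z)}{U(x,o)U(o,z)}.$$

Suppose $r<|x|\le2r$, $|z|\le2r$ and $\angle_o(x,z)\ge\vartheta/2$, with $r$ large. Until the time $T$ of Lemma \ref{pre}, the path stays at distance at least $r-C$ from $z$. Thus $G_\lambda(x,z)=\E_x[e^{\lambda T}G_\lambda(\omega_T,z)]$. We also have $\E_x[e^{\lambda T}U(\omega_T,o)]\le U(x,o)$ and $U(x,o)U(o,z)\ge e^{-Cr}$. For large $A$, these facts and \eqref{GU} give
$$\Theta_\lambda(x,z)\le(1+Ce^{-r})\Big(e^{-r}+\sup\{\Theta_\lambda(x',z):|x'|=r,\ \angle_o(x,x')\le C/r\}\Big).$$
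Apply this to each variable for $r=2^jr_0,\dots,2r_0,r_0$. The total loss of angle is at most $C/r_0\le\vartheta/2$, and the errors are summable. We end with two points of $\overline B(o,r_0)$, where $\Theta_\lambda$ is bounded.
\end{proof}

\begin{rem}\label{unif}
For a given $\lambda$, the upper constant in \eqref{anc} is controlled by $D,n,a,b$, the separation of $O$, its covering radius in $X_1$, and any upper bound for $S(\lambda)$.
\end{rem}

By (G2), for $x\notin H$ we obtain
\begin{equation}\label{ancH}
U(x,z)\asymp\begin{cases}U(x,x_H)U(x_H,z)&\text{if }z\in H,\\
U(x,x_H)U(x_H,z_H)U(z_H,z)&\text{if }z\notin H,\ d(\pi_Hx,\pi_Hz)\ge D_0.\end{cases}
\end{equation}

\subsection{Identification of the boundary}
A positive $\lambda$-harmonic function $h$ has a \emph{pole} at $\xi\in\partial X$ if $h/U(o,\cdot)$ is bounded outside each neighborhood of $\xi$ in $\overline X$.

\begin{prop}\label{pole}
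For each $\xi$ there is exactly one positive $\lambda$-harmonic function $K_\lambda(\cdot,\xi)$ with a pole at $\xi$ and value $1$ at $o$. No function has two poles.
\end{prop}
\begin{proof}
\step{Step 1. Reduction to minimal functions:}
By \eqref{anc}, any limit of $K_{\lambda_j}(\cdot,z_j)$ with $\lambda_j\to\lambda$ and $z_j\to\xi$ has a pole at $\xi$, with uniform bounds. The Green function has no positive $\lambda$-harmonic minorant, so no function has two poles. Hence the pole is a continuous function on the Martin boundary.

Let $h$ have a pole at $\xi$, and write it as an integral of minimal Martin kernels. Consider the part of the integral whose poles lie in a compact subset of $\partial X\setminus\{\xi\}$. It is bounded by $CU(o,\cdot)$ everywhere, so it vanishes. It therefore suffices to show that two minimal Martin kernels $h,h'$ with a pole at $\xi$ are comparable.

\step{Step 2. Non-parabolic points:}
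The ray $[o,\xi)$ contains points $y_j\in X_0$ tending to $\xi$. By \eqref{anc}, for each $x$ and all large $j$, both $h(x)$ and $h'(x)$ are comparable to $U(x,y_j)/U(o,y_j)$.

\step{Step 3. Parabolic points:}
Let $\xi=\xi_H$. By \eqref{anc} and (G2),
\begin{equation}\label{out}
h(x)\asymp U(x,\pi_Hx)h(\pi_Hx)\qquad(x\notin H).
\end{equation}
Let $N$ be a nilpotent subgroup of finite index in the stabilizer of $H$, with upper central series $(Z_j)$. We show by induction that $h$ is $Z_j$-invariant. Take a compact set $E\subset\partial H$ with $NE=\partial H$. An element $g\in Z_{j+1}$ moves the points $x$ of the rays from $E$ to $\xi$ a bounded distance. For $g'\in N$, the inductive hypothesis and the Harnack inequality give $h(gg'x)=h(g'gx)\le Ch(g'x)$. So $h\circ g\le Ch$ on $H$, and on $X$ by \eqref{out}. By minimality, $h\circ g=c\,h$. Since $|g^lo|=o(|l|)$, the Harnack inequality forces $c=1$.

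Thus $h$ and $h'$ are $N$-invariant. Let $H'\subset H$ be a smaller horoball based at $\xi$. The diameter of $N\backslash\partial H'$ is bounded independently of $H'$. So $h/h'$ is uniformly comparable to a constant on $\partial H'$.

By \eqref{easy} and \eqref{out}, the $h$-transformed process started at $x\notin H$ hits $\overline B(\pi_Hx,1)$ with probability at least $c$. Hence it hits $H'$ with probability at least $c(H')>0$ from every point, and therefore almost surely. This means that $h(x)=\E_x[e^{\lambda T}h(\omega_T)]$ outside $H'$, where $T$ is the hitting time of $H'$. The same holds for $h'$. So $h/h'$ is uniformly comparable to $h(o)/h'(o)=1$ outside $H'$. Now let $H'$ shrink to $\xi$.
\end{proof}

Theorem \ref{T2} follows from the proposition. Step 1 also shows that $K_\lambda(x,z)$ is jointly continuous at $z\in\partial X$.

\begin{lem}\label{naim}
The function $\Theta_\lambda(x,z)$ extends to a positive continuous function of $\lambda\in[0,\lambda_0]$ and $x,z\in\overline X$, away from the pairs $x=z\in\partial X$.
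\end{lem}
\begin{proof}
Only the case $x\to\xi$, $z\to\eta\ne\xi$ remains, and by continuity in $\lambda$ we may let $\lambda$ vary in $[0,\lambda_0)$. Composing $\theta_\xi$ with a cutoff gives a Lipschitz function $\chi$ which is $0$ near $\xi$ and $1$ near $\eta$, with $|\nabla\chi(y)|\le Ce^{-a|y|/2}1_{X_1}(y)$. Write $K_x=K_\lambda(\cdot,x)$. Green's formula gives
$$\frac{G_\lambda(x,z)}{G_\lambda(x,o)G_\lambda(o,z)}=\int\langle\nabla\chi,K_x\nabla K_z-K_z\nabla K_x\rangle .$$
By \eqref{anc} and the gradient estimate, the integrand is at most $Ce^{-a|y|/2}U_{\lambda_0}(o,y)^21_{X_1}(y)$. This is integrable by Lemma \ref{sph}, so dominated convergence applies. Positivity follows from \eqref{easy}.
\end{proof}

Let $k_{H,\lambda}$ be the multiple of $K_\lambda(\cdot,\xi_H)$ which equals $1$ on $O_H$. It exists because Step 3 implies invariance under the stabilizer of $H$. Outside $H$ we have $k_{H,\lambda}(x)\asymp U(x,x_H)$. Applying Lemma \ref{naim} at each end sharpens \eqref{ancH}: uniformly in $\lambda$ and $x,z\notin H$,
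\begin{equation}\label{sharp}
U(x,z)\sim k_{H,\lambda}(x)\,U(x_H,z_H)\,k_{H,\lambda}(z)\qquad\text{as }d(x_H,z_H)\to\infty .
\end{equation}
The same holds for points at bounded depth in $H$, with $x_H,z_H$ any points of $O_H$ at bounded distance from them.

\section{Green functions along hyperbolic cusps}\label{S4}
In this section $M$ has hyperbolic cusps. We fix one cusp and drop its index. Write $H=\R^m\times[0,\infty)$ with metric $dr^2+e^{-2r}dx^2$, so that $P$ is a lattice in $\R^m$. Let $\lambda=m^2/4-s_\lambda^2<\lambda_0$. For $f=e^{mr/2}\phi$, with $\hat\phi$ the unitary Fourier transform in $x$,
\begin{equation}\label{form}
\begin{gathered}
\int_H|\nabla f|^2-\lambda|f|^2=q(\phi)+s_\lambda^2\|\phi\|^2-\frac m2\int_{\partial H}|f|^2,\\
q(\phi)=\iint\big(|\partial_r\hat\phi|^2+|k|^2e^{2r}|\hat\phi|^2\big)\,dr\,dk .
\end{gathered}
\end{equation}
For given boundary values, the minimizer is the Poisson extension. It has Fourier multiplier $\mathsf K_{s_\lambda}(|k|e^r)/\mathsf K_{s_\lambda}(|k|)$, where $\mathsf K$ is the modified Bessel function. The square of this multiplier has integral in $r$ at most
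$$\ell(k)=C\min\big(s_\lambda^{-1},\log(2+|k|^{-1})\big).$$
The minimum of $q+s_\lambda^2\|\cdot\|^2$ is given by the multiplier $s_\lambda+e_{s_\lambda}(k)$, where
$$e_\nu(k)=\min_{\zeta(0)=1}\int_0^\infty e^{-2\nu r}\big(\zeta'^2+|k|^2e^{2r}\zeta^2\big)dr=|k|\frac{\mathsf K_{\nu-1}(|k|)}{\mathsf K_\nu(|k|)} .$$
This is decreasing in $\nu$. As $k\to0$, we have $e_0(k)\to0$, and $e_\nu(k)\sim c(\nu)|k|^{2\nu}$ locally uniformly in $\nu\in(0,1)$.

Fix $\varphi\ge0$ in $C_c(X\setminus H)$ with $\langle k_{H,\lambda_0},\varphi\rangle=1$. Put $u(g)=\langle G_\lambda\varphi,g\varphi\rangle\asymp U(o,go)$ and $\hat u(k)=\sum_{g\in P}u(g)e^{ik\cdot g}\ge0$. We represent points $k$ of the dual torus by shortest vectors. Let
$$h=\hat u(0)^{-1}\sum_{g\in P}G_\lambda(g\varphi).$$
Then $\langle h,\varphi\rangle=1$, and $h(x)\le CU(x,x_H)$ outside $H$ by \eqref{anc}. On $H$, the function $h$ is the Poisson extension of a periodic function comparable to $1$. So $he^{-(m/2-s_\lambda)r}$ is comparable to $1$, and tends uniformly to a constant as $r\to\infty$.

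The number $1/\hat u(k)$ is the minimum of $\int_{P\backslash X}|\nabla f|^2-\lambda|f|^2$ among functions with $f(gx)=e^{ik\cdot g}f(x)$ and $\int\varphi f=1$. Writing $f=h\psi$, we get
$$\frac1{\hat u(k)}=\min_\psi\Big(\int_{P\backslash X}h^2|\nabla\psi|^2+\frac1{\hat u(0)}\int_X\varphi h|\psi|^2\Big).$$
Let $\cE_\lambda(k)$ be the infimum of the first term alone. Jensen's inequality and the local Poincar\'e inequality give
\begin{equation}\label{var}
\cE_\lambda(k)\le\hat u(k)^{-1}-\hat u(0)^{-1}\le\big(1+C\hat u(0)^{-1}\big)\cE_\lambda(k).
\end{equation}
A competitor $\psi$ of small energy is close to $1$ in $H^1$ on any fixed compact set. On each section of the cusp, $\|\nabla_x\psi\|\ge|k|\,\|\psi\|$. Taking $\zeta(r)=\|\psi(\cdot,r)\|$, we obtain
\begin{equation}\label{low}
\hat u(k)^{-1}\ge\cE_\lambda(k)\ge c\min(1,e_{s_\lambda}(k)).
\end{equation}

\begin{lem}\label{IT}
We have $I(\lambda_0)<\infty$. If $s=0$, then $T(\lambda_0)<\infty$. If $s>0$, then $T\le CJ$.
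\end{lem}
\begin{proof}
On $\partial H$ we have $G_\lambda(o,\cdot)\le C\sum_gu(g)\chi(\cdot-g)$, for a fixed smooth bump function $\chi$. Taking Poisson extensions and using Plancherel's theorem gives $I\le C\int\hat u^2\ell$ and $T\le C\int\hat u^3\ell$, with integrals over the dual torus. If $s>0$, then $\ell$ is bounded, and we use Lemma \ref{sph} and $J\asymp\int\hat u^3$. If $s=0$, then \eqref{low} gives $\hat u(k)\le C|k|^{-m/4}$ for $\lambda$ near $\lambda_0$.
\end{proof}

\begin{lem}\label{res}
Suppose that the cusp is resonant and $s\notin\{0,1\}$. Then $\alpha>2$, and the following hold as $\lambda\to\lambda_0$.
\begin{enumerate}
\item There is a continuous function $\cE$, homogeneous of degree $m/\alpha$ and positive away from $0$, such that uniformly in $k$,
$$\sum_{g\in P}U(o,go)e^{ik\cdot g}=(w+\cE(k))^{-1}+o(w^{-1}).$$
\item $J$ is bounded if $\alpha>3$, $J\sim c\log(1/w)$ if $\alpha=3$, and $J\sim cw^{\alpha-3}$ if $\alpha<3$.
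\item $-\partial_\lambda w\sim\int_{P\backslash(X\setminus H)}k_{H,\lambda}^2+\int_{P\backslash H}k_{H,\lambda_0}^2$, and the last integral is finite.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\hat u(0)\to\infty$, the sum defining $h$ is dominated by its distant terms. Hence $h\to k_{H,\lambda_0}$ locally uniformly.

\step{Step 1. Asymptotics of $\cE_\lambda$:}
Let $\varpi:X\to\R^m$ be the horizontal coordinate of $\pi_H$. Outside $H$ we have $|\nabla\varpi|\le Ce^{-ad(\cdot,H)}$. On a fundamental domain for $P$ in $X\setminus H$, it follows that $h^2|\nabla\varpi|^2\le CU_{\lambda_0}(o,y)^2e^{-2a|y|}$. This is integrable, by Lemma \ref{sph}, \eqref{ancH} and Lemma \ref{IT}. Let $(\lambda,k)\to(\lambda_0,0)$.

Suppose $s<1$. Test $\cE_\lambda$ with $e^{ik\cdot\varpi}\zeta(r)$, where $\zeta=1$ below height $R$ and is optimal above. The part below height $R$ costs $O_R(|k|^2)$. The part above costs $(c+o_R(1))e^{-2s_\lambda R}e_{s_\lambda}(e^Rk)$, where $o_R(1)\to0$ as $R\to\infty$. Conversely, near-minimizers tend to $1$ on compact sets, so the argument for \eqref{low}, started at height $R$, gives the matching lower bound. Thus $\cE_\lambda(k)\sim c|k|^{2s_\lambda}$. Put $\cE(k)=c|k|^{2s}$. If $|k|^s\ge\lambda_0-\lambda$, then $\cE_\lambda\sim\cE$. Otherwise both are $o(w)$.

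Suppose $s>1$. Now $h^2|\nabla\varpi|^2$ is dominated by an integrable function on the cusp as well. Define the positive definite quadratic form
$$\cE(k)=\inf_{\psi_0\in H^1_{\rm loc}(P\backslash X)}\int_{P\backslash X}k_{H,\lambda_0}^2|\nabla(k\cdot\varpi+\psi_0)|^2 .$$
Resonance means that $P\backslash X$ is recurrent for the weight $k_{H,\lambda_0}^2$. Hence smooth compactly supported $\psi_0$ suffice in the infimum. Testing with $e^{i(k\cdot\varpi+\psi_0)}$, with $\psi_0$ linear in $k$, gives $\cE_\lambda\le(1+o(1))\cE$. For near-minimizers $\psi$, the functions $(\psi-1)/(i|k|)$ are bounded in $H^1_{\rm loc}$. Their weak limits have periods $\lim k/|k|$. Lower semicontinuity gives the reverse inequality.

\step{Step 2. Completing the proof:}
In both cases \eqref{var} gives $\hat u(k)^{-1}\sim\hat u(0)^{-1}+\cE(k)$, and $\hat u$ is bounded away from $k=0$ by \eqref{low}. Since $\int\hat u^2\le C$, Fatou's lemma gives $\alpha>2$. By \eqref{sharp}, $u(g)\sim U(o,go)$ as $g\to\infty$ and $\lambda\to\lambda_0$. This proves (1). It also shows that $J$ is asymptotic to the mean of $\hat u^3$ when it is unbounded, because the terms of $J$ with a short side contribute $O(1)$ by Lemma \ref{sph}. Integrating $(w+\cE)^{-3}$ gives (2).

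By \eqref{der}, $-\partial_\lambda w=\int_{P\backslash X}\tilde h^2+O(w)$, where $\tilde h=w\sum_gU(\cdot,go)$. Outside $H$, we have $\tilde h\sim k_{H,\lambda}$ uniformly, by \eqref{sharp}. On $H$, we have $\tilde h\to k_{H,\lambda_0}$ and $\tilde h\le Ce^{(m/2-s)r}$. This proves (3).
\end{proof}

\section{Local limit theorem: the divergent case}\label{S5}
As in \cite{GL, G, LL}, we derive a differential equation for $S$. We identify its coefficient by a Patterson--Sullivan argument \cite{Su1}. Throughout the section we assume $I_i(\lambda_0)<\infty$ for all $i$. By Lemmas \ref{NT} and \ref{IT}, this holds in the settings of Theorems \ref{T3} and \ref{T4}.

Applying \eqref{ancH} in each horoball gives
\begin{equation}\label{tight}
\int_XU(o,y)^2dy\le CS,\qquad\int_{X\setminus X_R}U(o,y)^2dy\le\epsilon(R)S,
\end{equation}
where $\epsilon(R)\to0$. If $M$ is convergent, \eqref{der} now shows that $\int_1^\infty te^{\lambda_0t}p(t,o,o)\,dt<\infty$, so \eqref{LLT} fails. From now on $M$ is divergent. Define measures on $\overline X$ by
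$$\mu_\lambda=S^{-1}\sum_{x\in O}U(o,x)^2\delta_x,\qquad\nu_\lambda=S^{-1}U(o,y)^2dy .$$

\begin{lem}\label{PS}
As $\lambda\to\lambda_0$, we have $\mu_\lambda\to\mu$ and $\nu_\lambda\to\kappa\mu$. Here $\mu$ is a probability measure with support $\partial X$, and $0<\kappa<\infty$.
\end{lem}
\begin{proof}
Any limit point $\mu$ of either family lives on $\partial X$. It is \emph{conformal}, that is, $d\gamma_*\mu/d\mu=K_{\lambda_0}(\gamma o,\cdot)^2$. By \eqref{ancH} and \eqref{tight}, both families give $\{z:|\pi_{H_i}z|>R\}$ mass at most
$$C\sum_{g\in P_i,\ |go|>R-C}U_{\lambda_0}(o,go)^2+S^{-1}I_i .$$
By Lemma \ref{sph}, $\mu$ gives no mass to parabolic points.

We show that there is only one such conformal probability measure. Finitely many translates of any non-empty open set cover $\partial X$. So that set has measure at least $c>0$, uniformly over conformal probability measures. For $x=\gamma o$, consider the shadow $V_D(x)=\{\xi:d(x,[o,\xi))<D\}$. For large $D$, the complement of $\gamma^{-1}V_D(x)$ has small diameter. On $V_D(x)$ we have $K_{\lambda_0}(x,\cdot)\asymp U_{\lambda_0}(o,x)^{-1}$, by \eqref{anc}. Hence $\mu(V_D(x))\asymp U_{\lambda_0}(o,x)^2$.

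Every non-parabolic point lies in arbitrarily small shadows. By the Vitali covering lemma, two measures $\mu,\mu'$ as above satisfy $\mu'\ge c\mu$. Take $c$ maximal. If $c<1$, the same inequality for $(\mu'-c\mu)/(1-c)$ contradicts maximality. So $\mu=\mu'$.

Finally, let $F$ be a fundamental domain meeting each $X_R$ in a bounded set. Then
$$\nu_\lambda(X_R)=\int_{F\cap X_R}\int\frac{U(y,z)^2}{U(o,z)^2}\,d\mu_\lambda(z)\,dy$$
converges to a positive limit. By \eqref{tight}, so does $\nu_\lambda(X)$.
\end{proof}

\begin{prop}\label{ode}
If $T_i(\lambda_0)<\infty$ for all $i$, then $S'\sim cS^3$. If the cusps are hyperbolic, $s>0$ and $\sum J_i(\lambda_0)=\infty$, then $S'\sim S^3\sum c_iJ_i$ for some $c_i>0$.
\end{prop}
\begin{proof}
By \eqref{der}, $S'=2\mathcal T+O(S)$. Here $\mathcal T$ is the integral of $U(x_1,x_2)U(x_2,x_3)U(x_3,x_1)$ over the triples $\mathbf x\in\G\backslash(O\times O\times X)$.

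\step{Step 1. Triangles centered in the thick part:}
Let $\chi$ be a continuous cutoff which is $1$ on $[0,R]$ and $0$ beyond $R+1$. Put
$$f(\mathbf x)=\prod_{j<l}\chi\big(d(o,[x_j,x_l])\big),\qquad f_R(\mathbf x)=f(\mathbf x)\Big/\max\Big(1,\sum_\gamma f(\gamma\mathbf x)\Big).$$
On the support of $f$, only a fixed finite set of $\gamma$ contributes. So $f_R$ is continuous on $\overline X^3$, and it vanishes near triples with two equal ideal points. The sum $\sum_\gamma f_R(\gamma\mathbf x)$ is at most $1$, and equals $1$ if some point of $O$ is within $R$ of all three sides. The part of $\mathcal T$ weighted by this sum is
$$S^3\int f_R(\mathbf x)\prod_{j<l}\Theta_\lambda(x_j,x_l)\,d\mu_\lambda(x_1)\,d\mu_\lambda(x_2)\,d\nu_\lambda(x_3)\sim c_RS^3,$$
by Lemmas \ref{naim} and \ref{PS}. For large $R$ we have $c_R>0$.

\step{Step 2. Triangles centered in a horoball:}
The remaining triples have a center at depth at least $R-C$ in some $H$. Move $H$ to $H_i$ and $(x_1)_H$ to $o$. By (G3), the projections of the vertices outside $H$ are far apart. So \eqref{ancH} applies to all three sides. Each vertex outside $H$ contributes a factor $U(x_j,(x_j)_H)^2$, whose sum or integral is at most $CS$.

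Thus the triples with $x_3\in H$ contribute at most $CS^2T_i^R$, and the others at most $CS^3J_i^R$. Here the superscript restricts the sum to $|go|\ge R-C$. If the $T_i(\lambda_0)$ are finite, these tails tend to $0$ as $R\to\infty$. This proves the first claim.

For the second claim, Step 1 contributes $O_R(S^3)$. The triples with $x_3\in H$ contribute $O(S^2\sum J_i)$, by Lemma \ref{IT}. Both are negligible. For the other triples, $H$ is unique by (G3), and \eqref{sharp} gives the contribution
$$(1+o_R(1))\sum_i\big(J_i+O_R(1)\big)\Big(\sum_{x\in P_i\backslash O}k_{H_i,\lambda}(x)^2\Big)^2\int_{P_i\backslash(X\setminus H_i)}k_{H_i,\lambda}^2 .$$
Now $k_{H_i,\lambda}(x)=\Theta_\lambda(x,\xi_{H_i})U(o,x)$, and $P_i$ acts cocompactly on $\partial X\setminus\{\xi_{H_i}\}$. A continuous partition of unity for $P_i$ and Lemma \ref{PS} show that the last sum and the last integral are each asymptotic to a positive multiple of $S$.
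\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} and of Theorem \ref{T4} (1), (2)]
In Theorem \ref{T3} and in case (1), the $T_i(\lambda_0)$ are finite by Lemmas \ref{NT}, \ref{IT} and \ref{res}. Put $\delta=\lambda_0-\lambda$. Integrating $S'\sim cS^3$ gives $S\sim c\delta^{-1/2}$.

In case (2), let $W=\int_\lambda^{\lambda_0}S$. Lemma \ref{res}(3) and the end of the previous proof give $w_i\sim c_iW$ for each resonant cusp. By Lemma \ref{res}(2),
$$\frac{d(1/S)}{dW}=\frac{S'}{S^3}\sim cW^{\alpha-3}\quad(\alpha<3),\qquad\frac{d\delta}{dW}=\frac1S .$$
For $\alpha=3$, the power is replaced by $\log(1/W)$. Integrating twice gives $S\sim c\delta^{-(\alpha-2)/(\alpha-1)}$ for $\alpha<3$, and $S\sim c(\delta\log(1/\delta))^{-1/2}$ for $\alpha=3$.

In all cases, \eqref{der} and Lemma \ref{PS} give
$$\int_1^\infty te^{-\delta t}e^{\lambda_0t}p(t,x,y)\,dt\sim\kappa S\int K_{\lambda_0}(x,\xi)K_{\lambda_0}(y,\xi)\,d\mu(\xi).$$
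By the spectral theorem, $e^{\lambda_0t}\big(p(t,x,x)+2p(t,x,y)+p(t,y,y)\big)$ is non-increasing in $t$. We apply Karamata's theorem and the monotone density argument \cite[\S1.7]{BGT} to this function, first with $x=y$ and then in general. We get $e^{\lambda_0t}p(t,x,y)\sim c(x,y)\,t^{-2}S(\lambda_0-1/t)$, as claimed.
\end{proof}

\section{Local limit theorem: the convergent case}\label{S6}
In this section we estimate directly the spectrum of $L=-\Delta-\lambda_0$ near $0$. We write $Q(f)=\int|\nabla f|^2-\lambda_0|f|^2$.

\subsection{A norm estimate}
The following estimate is modeled on Haagerup's inequality \cite{Ha}. Fix a large $D$. Define matrices on $\ell^2(O)$ by
$$\cA(y,x)=U(y,x)1_{\{d(y,[o,x])\le D\}},\qquad\cB=\mathrm{Id}+\sum_HU1_{O_H\times O_H}.$$
A superscript $>R$ keeps only the entries at distance greater than $R$. Let $S^{>R}$ be the corresponding tail of $S$.

Take $x,z\in O$. Either a center of $(o,x,z)$ is at bounded distance from some $y\in O$, or it is deep in some $H$. By \eqref{anc}, (G2) and (G3), we have respectively
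\begin{equation}\label{tri}
U(x,z)\le C\cA(y,x)\cA(y,z)\quad\text{or}\quad U(x,z)\le C\cA(x_H,x)U(x_H,z_H)\cA(z_H,z).
\end{equation}
In particular $U\le C\cA^*\cB\cA$ entrywise. Also $\|\cB\|\le1+\sum w_i^{-1}$.

\begin{lem}\label{haa}
We have $\|\cA\|\le CS$ and $\|\cA^{>R}\|^2\le CS\,S^{>R}$.
\end{lem}
\begin{proof}
We may assume $\lambda<\lambda_0$, so that $\|\cA\|<\infty$. Suppose that $y,y'$ are within $D$ of $[o,x]$, with $|y|\le|y'|$. Then $y$ is close to $[o,y']$, and $U(y,x)\le CU(y,y')U(y',x)$. Summing over $x$ gives
$$\cA^{>R}(\cA^{>R})^*\le CS^{>R}(\cA'+\cA'^*)$$
entrywise, where $\cA'$ is defined with a larger $D$. By (G4) and \eqref{har}, $\|\cA'\|\le C\|\cA\|$. So $\|\cA^{>R}\|^2\le CS^{>R}\|\cA\|$. Taking $R<0$ gives the first bound, and the second follows.
\end{proof}

\begin{coro}\label{hardy}
The manifold $M$ is convergent and not resonant if and only if, for one (equivalently, every) $R\ge0$, there is $c>0$ such that
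\begin{equation}\label{H}
Q(f)\ge c\int_{X_R}|f|^2\qquad\text{for all }f\in H^1(X).
\end{equation}
If the cusps are hyperbolic, this forces $s=0$.
\end{coro}
\begin{proof}
The inequality says that $1_{X_R}G_{\lambda_0}1_{X_R}$ is bounded. By \eqref{har}, this is equivalent to the boundedness of $U_{\lambda_0}$ on $\ell^2(O)$. That boundedness implies that $S$ and the $w_i^{-1}$ are finite at $\lambda_0$. The converse follows from \eqref{tri} and Lemma \ref{haa}.

For hyperbolic cusps, $Q(f)\ge s^2\|f\|^2$ if $f$ is supported in the horoballs, by \eqref{form}. A partition of unity gives, for all $f$,
\begin{equation}\label{ims}
Q(f)\ge s^2\|f\|^2-C\int_{X_1}|f|^2 .
\end{equation}
If $s>0$, then \eqref{H} and \eqref{ims} give $Q\ge c\|\cdot\|^2$, contrary to the definition of $\lambda_0$.
\end{proof}

From now on the cusps are hyperbolic. To prove cases (3) and (4), it suffices to show that
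\begin{equation}\label{goal}
\langle e^{-tL}\varphi,\varphi\rangle/\rho(t)\ \text{ has a finite positive limit for every non-zero }\varphi\ge0\text{ in }C_c(X).
\end{equation}
Indeed $\rho(t+1)\sim\rho(t)$. So \eqref{goal} and the parabolic Harnack inequality make $e^{\lambda_0t}p(t,\cdot,\cdot)/\rho(t)$ locally bounded above and below, and hence equicontinuous. Polarization shows that this family has only one limit point.

Fix such a $\varphi$, and define $\Phi:L^2(X)\to\ell^2(O)$ by $\Phi f(\gamma o)=\langle f,\gamma\varphi\rangle$. We write $\tau$ for the von Neumann trace of $\G$-equivariant operators, and measure ranks by the associated dimension \cite[Ch.~1]{Lu}. We have $|\tau(Y)|\le\|Y\|\operatorname{rank}Y$, and injective equivariant maps do not decrease dimension. Also $\tau(\Phi F(L)\Phi^*)=\langle F(L)\varphi,\varphi\rangle$.

\subsection{Resonant cusps}
\begin{proof}[Proof of Theorem \ref{T4} (3)]
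Here $H$ ranges over the resonant horoballs, and $k_H=k_{H,\lambda_0}$. By Lemma \ref{res}(3) and \eqref{tight}, $w_i\sim\beta_i(\lambda_0-\lambda)$ with $0<\beta_i<\infty$. On $\bigoplus_H\ell^2(O_H)$, let $\cB_\lambda$ be the block diagonal matrix with entries $U$. Let $\beta$ and $\cE$ act on the blocks of the $i$-th cusp as $\beta_i$ and as the Fourier multiplier $\cE_i$. Define $W_l:\bigoplus_H\ell^2(O_H)\to\ell^2(O)$ by
$$W_lv(x)=\sum_{H:\ d(x,x_H)\le l}\langle k_H,\gamma\varphi\rangle\,v_H(x_H),\qquad x=\gamma o .$$

\step{Step 1. Approximation of the resolvent:}
We claim that
\begin{equation}\label{app}
\lim_{l\to\infty}\limsup_{\lambda\to\lambda_0}\,(\lambda_0-\lambda)\big\|\Phi G_\lambda\Phi^*-W_l\cB_\lambda W_l^*\big\|=0 .
\end{equation}
Take $R$ much larger than $l$. Replacing $\cB_\lambda$ by $\cB_\lambda^{>R}$ changes the operator by a bounded amount. At most one $H$ then contributes to each entry, since the neighborhoods of two horoballs have bounded intersection. Where one does, \eqref{sharp} shows that the two entries agree up to a factor $1+o_R(1)$, for $\lambda$ near $\lambda_0$. These entries give an error of norm $o_R(1)/(\lambda_0-\lambda)$.

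For the other entries of $\Phi G_\lambda\Phi^*$ we use \eqref{tri}. The first alternative, the non-resonant horoballs, and the case $d(x_H,z_H)\le R$ give operators of bounded norm. In the remaining case $d(x,x_H)>l$ or $d(z,z_H)>l$. This gives norm at most $C\|\cA^{>l}\|\|\cB\|\|\cA\|$. Lemma \ref{haa} now proves \eqref{app}.

\step{Step 2. Functional calculus:}
By \eqref{app} and Lemma \ref{res}(1), the function $F(x)=(x+z)^{-1}$, $z>0$, satisfies
\begin{equation}\label{fc}
\lim_{l\to\infty}\limsup_{\delta\to0}\big\|\Phi F(L/\delta)\Phi^*-W_l\,\beta^{-1}F\big(\cE/(\beta\delta)\big)W_l^*\big\|=0 .
\end{equation}
The span of these functions is dense in $C_0[0,\infty)$. Given $F\in C_c[0,\infty)$ and $\epsilon>0$, we can therefore find $F_1$ in the span and a large $z$ with $|F-F_1|\le\epsilon z/(x+z)$. Both maps in \eqref{fc} preserve positivity. Hence \eqref{fc} holds for $F$.

\step{Step 3. Ranks and traces:}
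Let $v$ be a positive $\lambda_0$-harmonic function, so that $Q(f)=\int v^2|\nabla(f/v)|^2$. The Poincar\'e inequality on balls about the points of $O$ gives $Q(f)+\|\Phi f\|^2\ge c\int_{X_1}|f|^2$. With \eqref{ims}, this gives $Q(f)+\|\Phi f\|^2\ge c\|f\|^2$. So for small $\delta$, the map $\Phi$ is uniformly bounded below on the range of $E_\delta=1_{[0,\delta]}(L)$.

Now $\delta\,\Phi G_{\lambda_0-\delta}\Phi^*\ge\frac12\Phi E_\delta\Phi^*$. By \eqref{fc}, the left side is the sum of an operator of arbitrarily small norm and one of rank $O(\delta^\alpha)$. Therefore $\tau(E_\delta)=O(\delta^\alpha)$.

For $F\in C_c[0,\infty)$, both operators in \eqref{fc} thus have rank $O(\delta^\alpha)$, uniformly in $l$. So we may compare their traces. The diagonal blocks of $W_l^*W_l$ are scalars. They increase with $l$ to $\sum_{\gamma\in P_i\backslash\G}\langle k_{H_i},\gamma\varphi\rangle^2$, which is finite because $M$ is convergent. By the homogeneity of $\cE_i$,
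$$\delta^{-\alpha}\langle F(L/\delta)\varphi,\varphi\rangle\longrightarrow\sum_ic_i\sum_{H\in\G H_i}\langle k_H,\varphi\rangle^2\int_0^\infty F(x)x^{\alpha-1}dx .$$
Hence $\langle E_\delta\varphi,\varphi\rangle\sim c\delta^\alpha$. Taking the Laplace transform gives \eqref{goal} with $\rho(t)=t^{-\alpha}$.
\end{proof}

\subsection{The stretched exponential law}
Now assume \eqref{H}, so that $\lambda_0=m^2/4$. Shrink the horoballs so that they miss the support of $\varphi$, and let $\Sigma=\partial X_0$. Let $\Pi$ be the Fourier projection onto $|k|\le k_0$ on every horosphere and horoball.

Let $\mathcal R$ be the norm closure of the algebra of equivariant operators on $L^2(\Sigma)\oplus\ell^2(O)$ with bounded kernels of finite range. For $Y\in\mathcal R$ acting on $L^2(\Sigma)$, put
$$\fa_i(Y)=\lim_{R\to\infty}\langle Y1_{B_R},1_{B_R}\rangle/|B_R|,$$
where $B_R$ is a Euclidean ball of radius $R$ in $\partial H_i$. For a kernel of finite range, this is the mean of the periodic function $Y1_{\partial H_i}$ on $\partial H_i$. It is a bounded linear functional. Let $\fa(Y)$ be multiplication by $\fa_i(Y)$ on $\G\partial H_i$.

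\begin{lem}\label{dec}
For such $Y$, we have $\|\Pi(Y-\fa(Y))\Pi\|\to0$ as $k_0\to0$.
\end{lem}
\begin{proof}
We may assume that $Y$ has a bounded kernel of finite range. Functions $v$ in the range of $\Pi$ satisfy $\|\nabla v\|\le k_0\|v\|$. So on such functions, the block of $Y$ on $\partial H$ is multiplication by $Y1_{\partial H}$, up to $O(k_0)$. For small $k_0$, compressing this periodic multiplier by $\Pi$ leaves only its mean.

For the other blocks, order the horoballs by their distance from $o$. If $H'$ precedes $H$, then $\pi_H(H')$ is at bounded distance from $\pi_Ho$. Otherwise (G2) would give $d(o,H')>d(o,H)$. So $\partial H$ interacts with earlier horospheres only through a ball $Z_H\subset\partial H$ of bounded radius. With $Z=\bigcup Z_H$, the off-diagonal part of $Y$ is $1_ZY_1+Y_21_Z$, where $Y_1,Y_2$ are bounded. Finally $\|1_Z\Pi\|\le Ck_0^{m/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4} (4)]
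We compute the density of states of $L_\epsilon=L+\epsilon\Phi^*\Phi$ for small $|\epsilon|$, and then differentiate in $\epsilon$. By \eqref{H}, $L_\epsilon\ge0$.

\step{Step 1. The Green operator on the horospheres:}
By \eqref{form}, the quadratic form of $L_\epsilon$ is $Q^0_\epsilon(f|_{X_0})+q(\phi)$. Here $q$ is summed over all horoballs, and
$$Q^0_\epsilon(f)=\int_{X_0}\Big(|\nabla f|^2-\frac{m^2}4|f|^2\Big)-\frac m2\int_\Sigma|f|^2+\epsilon\|\Phi f\|^2 .$$
Minimizing over the horoballs gives the form $Q^0_\epsilon(f)+\langle e_0f,f\rangle_\Sigma$ on $H^1(X_0)$. It is coercive, by \eqref{H} and the trace inequality $\|f\|_\Sigma^2\le C\|f\|\,\|f\|_{H^1}$. Let $\cG_\epsilon$ be its inverse, compressed to $L^2(\Sigma)$.

Put $\Psi f=(f|_\Sigma,\Phi f)$. Since $|s_\lambda+e_{s_\lambda}-e_0|\le s_\lambda$, coercivity shows that $\Psi G_\lambda\Psi^*\to\Psi G_{\lambda_0}\Psi^*$ in norm. For $\lambda<\lambda_0$, the integral $\Psi G_\lambda\Psi^*=\int e^{\lambda t}\Psi e^{t\Delta}\Psi^*dt$ converges in norm, by the trace inequality. Its integrand lies in $\mathcal R$, by the Gaussian bound. So $\Psi G_{\lambda_0}\Psi^*\in\mathcal R$. In terms of its blocks,
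$$\cG_\epsilon=\cG_{\Sigma\Sigma}-\epsilon\,\cG_{\Sigma O}(1+\epsilon\,\cG_{OO})^{-1}\cG_{O\Sigma}\in\mathcal R .$$
Thus $\fa_i(\epsilon)=\fa_i(\cG_\epsilon)$ is analytic near $0$. The blocks have positive kernels, so $\fa_i(0)>0$ and $\fa_i'(0)<0$.

\step{Step 2. Reduction to one dimension:}
Fix $\epsilon$ and a small $\eta>0$. Remove the low frequencies in the horoballs by setting
$$Q'(f)=Q_\epsilon^0(f)+q((1-\Pi)\phi),\qquad\|f\|'^{\,2}=\|f\|^2-\|\Pi\phi\|^2 .$$
This replaces $e_0$ by $(1-\Pi)e_0$ in Step 1, and $\|\Pi e_0\|\to0$ as $k_0\to0$. So for small $k_0$ we still have $Q'(f)\ge c\|f\|^2_{H^1(X_0)}$, and the new Green operator $\cG'$ is close to $\cG_\epsilon$. By Lemma \ref{dec}, we can fix $k_0$ so that $\|\Pi(\cG'-\fa)\Pi\|\le\eta/2$, where $\fa=\fa(\cG_\epsilon)$.

Among functions with $\Pi f|_\Sigma=v$, the minimum of $Q'(f)$ is $\langle(\Pi\cG'\Pi)^{-1}v,v\rangle$. The minimizer is a bounded linear function of $v$. Moreover $q((1-\Pi)\phi)\ge k_0^2\|(1-\Pi)\phi\|^2$, so $\|f\|'^{\,2}\le C(k_0)Q'(f)$. Consequently, for small $\sigma$,
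$$\langle L_\epsilon f,f\rangle-\sigma^2\|f\|^2\ge\langle(\fa+\eta)^{-1}v,v\rangle+q(\Pi\phi)-\sigma^2\|\Pi\phi\|^2 .$$
The reverse inequality, with $\fa-\eta$, holds for the minimizing extension of any given $\Pi\phi$.

Let $N_\epsilon(\sigma)=\tau(1_{[0,\sigma^2)}(L_\epsilon))$. By the min-max principle for the von Neumann dimension, it lies between the two numbers
\begin{equation}\label{count}
\sum_i\frac{\operatorname{vol}(P_i\backslash\partial H_i)}{(2\pi)^m}\int_{|k|\le k_0}n_{\fa_i(\epsilon)\pm\eta}(k,\sigma)\,dk .
\end{equation}
Here $n_A(k,\sigma)$ counts the eigenvalues below $\sigma^2$ of $-\partial_r^2+|k|^2e^{2r}$ on $[0,\infty)$, with boundary condition $A\phi'(0)=\phi(0)$.

\step{Step 3. Counting eigenvalues:}
The decaying solution at energy $\sigma^2$ is $\mathsf K_{i\sigma}(|k|e^r)$. Write $\Gamma(\cdot)$ for Euler's function in the next formula. We have
$$\mathsf K_{i\sigma}(z)=\frac1\sigma\operatorname{Im}\Big[\Gamma(1+i\sigma)\Big(\frac z2\Big)^{-i\sigma}\sum_{j\ge0}\frac{(z^2/4)^j}{j!\,(1-i\sigma)_j}\Big].$$
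The bracket has modulus $1+O(z^2+\sigma^2)$ and argument $\vartheta=\sigma\big(\log(2/z)-\gamma_E+O(z^2+\sigma^2)\big)$, where $\gamma_E$ is Euler's constant. These expansions may be differentiated by $z\partial_z$. The boundary condition at $z=|k|$ becomes $\tan\vartheta=-A\sigma(1+O(z^2))$.

Eigenvalues increase with $|k|$, and the $j$-th eigenfunction has $j-1$ zeros. So the $j$-th eigenvalue is below $\sigma^2$ exactly when
$$|k|<2\exp\big(A-\gamma_E-j\pi/\sigma+o(1)\big),$$
where $o(1)\to0$ as $\sigma\to0$, uniformly in $j\ge1$. Insert this in \eqref{count} and let $\eta\to0$. We get
$$N_\epsilon(\sigma)\sim b(\epsilon)e^{-m\pi/\sigma},\qquad b(\epsilon)=c(m)\sum_i\operatorname{vol}(P_i\backslash\partial H_i)\,e^{m\fa_i(\epsilon)} .$$

\step{Step 4. Completing the proof:}
We have $\tau(e^{-tL_\epsilon})=\int_0^\infty2t\sigma e^{-t\sigma^2}N_\epsilon(\sigma)\,d\sigma$, which is finite because $M$ has finite volume. The function $t\sigma^2+m\pi/\sigma$ has minimum $3(\pi m/2)^{2/3}t^{1/3}$ at $\sigma=(m\pi/2t)^{1/3}$, where its second derivative is $6t$. Laplace's method gives
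$$\frac{\tau(e^{-tL_\epsilon})}{t\rho(t)}\longrightarrow c\,b(\epsilon),$$
with $c$ depending only on $m$.

Put $V=\Phi^*\Phi$. By Duhamel's formula, $\epsilon\mapsto\tau(e^{-tL_\epsilon})$ has second derivative $t\int_0^t\tau(Ve^{-t'L_\epsilon}Ve^{-(t-t')L_\epsilon})\,dt'\ge0$. Its first derivative at $0$ is $-t\langle e^{-tL}\varphi,\varphi\rangle$. When convex functions converge to a differentiable function, their derivatives converge. Hence
$$\langle e^{-tL}\varphi,\varphi\rangle/\rho(t)\longrightarrow-c\,b'(0)>0 ,$$
which is \eqref{goal}.
\end{proof}

\section{Examples}\label{S7}
In this section we prove Theorem \ref{T5}.

\begin{proof}[Proof of (1)]
Let $\beta_\xi$ be a Busemann function, and let $W(x,\xi)=\Delta\beta_\xi(x)-m$. This function is continuous, $\G$-invariant and non-negative. It is not identically zero, since otherwise the Riccati equation would force constant curvature. For $v=e^{-m\beta_\xi/2}$,
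$$\int|\nabla f|^2-\frac{m^2}4|f|^2=\int v^2|\nabla(f/v)|^2+\frac m2\int W(\cdot,\xi)|f|^2 .$$
In particular $\lambda_0=m^2/4$. Since $\G$ acts minimally on $\partial X$, there is $R$ such that $\int_{B(y,R)}W(\cdot,\xi)\ge c$ for all $y\in O$ and all $\xi$. Summing Poincar\'e inequalities over these balls gives \eqref{H}.
\end{proof}

\begin{proof}[Proof of (2)]
Here $m/4\le s<1$, so $\alpha\le2$. By Lemma \ref{res}, $M$ is not resonant. By Corollary \ref{hardy}, it is divergent.
\end{proof}

\begin{proof}[Proof of (3)]
A cusp $dr^2+\exp(-2\int_0^r\varkappa)\,dx^2$ has curvatures between $-\varkappa^2$ and $-\varkappa^2+\varkappa'$. Scale the hyperbolic metric to curvature $-4$, and let $\varkappa$ decrease from $2$ to $1$ in each cusp. By (1), the result is in case (4). We now dig a shallow well far out in its cusps.

\step{Step 1. The metrics:}
In the hyperbolic cusps just obtained, take
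$$\varkappa=1-\theta\eta\,\chi((r-R)/l),\qquad\theta\in[0,1].$$
Here $0\le\chi\le1$ is smooth, supported in $[0,3]$ and equal to $1$ on $[1,2]$. We fix $\eta$ small and then $l$ large, so that the curvature is pinched and negative. Constants below do not depend on $R$ or $\theta$.

With $f=\exp(\frac m2\int_0^r\varkappa)\phi$, formula \eqref{form} holds with $e^{2r}$ replaced by $\exp(2\int_0^r\varkappa)\asymp e^{2r}$, and with the additional potential
$$V_\theta=\frac{m^2}4(\varkappa^2-1)-\frac m2\varkappa',\qquad|V_\theta|\le m^2\eta .$$
The number $\lambda_0$ is continuous in $\theta$ and equals $m^2/4$ at $\theta=0$. At $\theta=1$, test functions in the well give $\lambda_0\le m^2/4-\eta/4$. So $s$ takes every value in $[0,\sqrt\eta/2]$. By Corollary \ref{hardy}, it suffices to show that all these metrics are convergent when $R$ is large.

\step{Step 2. A perturbation of small rank:}
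Let $\lambda_1=m^2/4-2m^2\eta$. Truncating $q$ at height $R$ lowers its minimum $e_0(k)$ by at most $1/R$, as one sees by multiplying the truncated minimizer by $1-r/R$. So the corresponding form on $H^1(X_0)$ is uniformly coercive for large $R$. The part of the energy above height $R$ is non-negative for $|k|\ge e^{-R}$, and for all $k$ if $\lambda\le m^2/4-m^2\eta$. In particular $\lambda_1<\lambda_0$.

Fix $\varphi$ supported in $X_0$. For $\lambda\in[\lambda_1,\lambda_0)$, it follows that $Y=\Phi G_\lambda\Phi^*$ is the sum of an operator of norm at most $C$ and one of rank at most $Ce^{-mR}$. For $\lambda=\lambda_1$, the second operator is absent. Let $\|\cdot\|_j$ be the $L^j$ norm for $\tau$, so that $\|Y\|_2^2\asymp S$. H\"older's inequality gives a constant $C_1$ with
$$S(\lambda_1)^{1/2}\le C_1,\qquad S^{1/2}\le C_1+Ce^{-mR/6}\|Y\|_3 .$$

\step{Step 3. Continuity argument:}
Suppose that $S(\lambda)^{1/2}\le3C_1$. By Remark \ref{unif}, the upper bound in \eqref{anc} then holds with a uniform constant. Splitting triangles at their centers, as in Proposition \ref{ode}, gives $\|Y\|_3^3\le CS^3(1+\sum J_i)$.

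Put $\nu^2=3m^2\eta$. The positive decaying solution of $\phi''=(V_\theta+s_\lambda^2)\phi$ satisfies $\phi'/\phi\ge-\nu$, since otherwise it would have a zero. So the proof of \eqref{low} gives $\hat u(k)\le C|k|^{-2\nu}$. Hence $J_i\le C$, provided that $6\nu<m$.

We conclude that $S^{1/2}\le3C_1$ implies $S^{1/2}\le C_1+Ce^{-mR/6}\le2C_1$, for large $R$. By continuity, $S^{1/2}\le2C_1$ on $[\lambda_1,\lambda_0)$. So the metric is convergent.
\end{proof}

\end{document}
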